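# LS-CS Interpolation: Recovering Fourier-Sparse Signals without a Frequency Gap from Nearly $k$ Samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reconstruction of a sum of $k$ complex sinusoids on $[0,1]$ from noisy samples. The frequencies are arbitrary points of $[-F,F]$, with no separation, and the noise is an arbitrary square-integrable function. The error must be within a constant factor of the noise norm plus $\delta$ times the signal norm. We give a polynomial-time algorithm that uses $O(k\log(2+F/k)+k\log^6(2k/\delta))$ samples, and we show that the first term is necessary, even with adaptive sampling. The algorithm treats shifted copies of a coarse grid as a sequence of frames. It recovers one frame by compressed sensing (CS). On the other frames it applies CS to least squares (LS) residuals, each of which contains only one unknown frequency. The analysis rests on a structure theorem: on each of logarithmically many subintervals, the windowed signal has only about $k$ significant Fourier coefficients. This theorem also gives a nonadaptive algorithm whose sample count and running time are both $k\,\mathrm{polylog}(kF/\delta)$.

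## I. Introduction

Suppose that we may sample
$$y(t)=x(t)+g(t),\qquad x(t)=\sum_{j=1}^k a_je^{2\pi if_jt},\qquad t\in[0,1],\tag{1}$$
where the $a_j\in\mathbb C$, the $f_j\in[-F,F]$ and the noise $g$ are unknown. This model underlies line spectral estimation in radar and spectroscopy. Nearby frequencies cannot be resolved in noise, but one can still ask for an accurate estimate of the function $x$. This task is called *Fourier interpolation*.

When the frequencies lie on a grid [6] or are well separated [5], a number of samples nearly linear in $k$ suffices. Without separation, the $a_j$ can be arbitrarily large compared with $x$, and those analyses fail. Chen, Kane, Price and Song [2] gave the first efficient algorithm for this case, with $\mathrm{poly}(k,\log(1/\delta))\log F$ samples. Song, Sun, Weinstein and Zhang [3] reduced the cost to $\tilde O(k^4\log F)$ samples and $\tilde O(k^{4\omega}\log F)$ time. Here $\omega$ is the matrix multiplication exponent and $\tilde O$ hides further logarithms. Chen and Price [4] obtained $\tilde O(k^4+k^2\log F)$ samples without an efficient algorithm.

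Recent preprints study extrapolation bounds for these signals [7], improved algorithms [8], and the relation to multiband signals [9]. As far as we know, their bounds remain superlinear in $k$. We have not checked their full statements and do not quote their exponents.

The question is whether removing the frequency gap has to cost any extra power of $k$. We show that it does not, in samples or in time. For large $F$, it costs only a constant factor in samples.

Our method for large $F$ shares its outline with Vaswani's LS-CS algorithm for tracking sparse signal sequences [1]. That algorithm spends many measurements on the first frame. In later frames it removes by LS whatever the known support explains, and runs CS on the residual, which is much sparser than the signal. We create such a sequence from the single signal (1). The first frame costs $k\,\mathrm{polylog}(k/\delta)$ samples, independently of $F$. Each of $O(\log F)$ later frames costs at most $4k$.

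We also use several other known ideas.

- Windowing $x$ to concentrate its spectrum in bands goes back to [2], where the total bandwidth is polynomial in $k$. Our nearly linear bound uses a smoothed form of Prony's annihilating filter.
- Undoing aliasing by shifts, and locating a frequency digit by digit, are standard in sparse Fourier transforms [6], [12].
- Our LS sample points come from the randomized barrier method of Chkifa and Dolbeault [14], which builds on [13]; see also [4].

For on-grid frequencies, LS residuals are used in [10], and clustered spectra are exploited in [11].

Sec. II develops the algorithm. Sec. III gives the structure theorem and the nearly linear time result. Sec. IV gives the main result and the lower bound, and Sec. V concludes. Proofs are in the Appendix.

### A. Notation

We write $e(z)=e^{2\pi iz}$. The norm $\|\cdot\|$ of a function is that of $L^2[0,1]$. The letter $C$ denotes absolute constants, and $a\lesssim b$ means $a\le Cb$. For an interval $I$, $|I|$ is its length, and $cI$ is the concentric half-open interval of length $c|I|$. Distances in $\mathbb Z_N$ are cyclic.

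For $v\in\mathbb C^N$, let $\|v\|_N^2=\frac1N\sum_{n=0}^{N-1}|v(n)|^2$, with inner product $\langle\cdot,\cdot\rangle_N$. The *frame* of a function $h$ at offset $u\in[0,1)$ is the vector $h_u(n)=h((n+u)/N)$. Thus
$$\int_0^1\|h_u\|_N^2\,du=\|h\|^2.\tag{2}$$

### B. Problem Definition and Some More Notation

The algorithm is given $k\ge1$, $F\ge2$ and $0<\delta\le1/2$. The functions $x$ and $g$ are fixed before it makes its random choices. It must output $\hat x$ with
$$\|\hat x-x\|\lesssim\nu,\qquad\nu:=\|g\|+\delta\|x\|.$$
This is the guarantee of [2], [3]. No estimate of $\nu$ is supplied. Running times count exact arithmetic operations, elementary function evaluations and uniform random draws.

**Definition 1 (parameters and intervals).** Let $L=\lceil\log_2(2k/\delta)\rceil$, $Q=2^L$ and $r=2L$. Let $\mathcal I$ consist of the $J=4L-2$ intervals
$$[2^{-i-1},2^{-i}),\qquad[1-2^{-i},1-2^{-i-1}),\qquad1\le i\le2L-1.$$
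Let $s=\lceil2k+512kL(1+\ln(256kL))\rceil$ and $S=sJ$.

These intervals partition $[Q^{-2},1-Q^{-2})$. Each satisfies $3I\subseteq[0,1]$, and no point lies in more than six of the intervals $2I$. Also $k\le Q/4$, $1/\delta\le Q$ and $S\lesssim kL^3\lesssim Q^2$.

**Definition 2 (windows).** Let $w$ be the indicator of $[-3/8,3/8]$ convolved with $r$ uniform probability densities on $[-\frac1{8r},\frac1{8r}]$. If $I$ has center $t_I$, put $w_I(t)=w((t-t_I)/(2|I|))$.

Then $0\le w_I\le1$, with $w_I=1$ on $I$ and $w_I=0$ outside $2I$. The upper bounds use two published results.

**Fact 1 ([15], [16]).** Every $x$ of the form (1) satisfies $\sup_{[0,1]}|x|\lesssim k\|x\|$.

**Fact 2 (sparse FFT [6, Thm. 4.9]).** Let $P$ be a power of two, $Y\in\mathbb C^P$ and $\delta\ge1/P$. A nonadaptive algorithm with $O(s\log^2P)$ queries and time lists the nonzero discrete Fourier coefficients of a vector $Y'$ such that, with probability at least $2/3$,
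$$\|Y-Y'\|_2\le2\min_Z\|Y-Z\|_2+\delta\|Y\|_2.$$
The minimum is over vectors $Z$ with at most $s$ nonzero Fourier coefficients.

## II. Least Squares CS-residual for Interpolation

A frame reveals frequencies only modulo $N$. We take $N=\mathrm{poly}(k/\delta)$, so the cost of recovering one frame does not depend on $F$. The recovered frame splits into at most $k$ significant narrowband waveforms. For each waveform, one integer is still unknown: the multiple of $N$ that aliasing removed.

When the offset $u$ changes, each waveform keeps its shape and is multiplied by a phase, which rotates at a rate set by that integer. The waveforms therefore act as a known support for every other frame. If we fit all but one of them by LS, the residual is a single noisy sinusoid in $u$. One-sparse CS then finds the missing integer, and the same samples serve all the waveforms.

### A. The Algorithm and More Notation

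Put $G=Q^9$ and $D=2SG$. Let $N$ be the least power of two with $N\ge Q^8D$, so that $\log N=O(L)$. Put $H=\lceil F/N\rceil+3$. For $I\in\mathcal I$ and $\rho\in\mathbb Z_N$, define
$$\phi_{I,\rho}(n)=1_I(n/N)\,e(\rho n/N).$$

*Initialization.* Draw $\theta$ uniformly from $[1-Q^{-2},1]$ and replace $y(t)$ by $y(\theta t)$.

1. *Initial CS.* Draw $u_0$ uniformly from $[0,1)$. For each $I$, apply Fact 2 to the entries of $(w_Iy)_{u_0}$ with $n/N\in2I$, and keep the $s$ largest coefficients. Do this $O(\log J)$ times independently. Select the outcome whose smallest surrounding ball containing a majority of the outcomes has the least radius. Write it as $\sum_\rho\hat c_{I,\rho}e(\rho n/N)$, where $\rho$ runs over the multiples of $1/(2|I|)$ in $\mathbb Z_N$.

2. *Grouping and deletion.* Among the residues with some $\hat c_{I,\rho}\ne0$, join those at distance at most $G$. Call the connected components *groups*. For a group $\gamma$, let
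$$q_\gamma=\sum_I\sum_{\rho\in\gamma}\hat c_{I,\rho}\phi_{I,\rho}.$$
Keep the $k$ groups with the largest $\|q_\gamma\|_N$, or all groups if there are fewer. Delete those with $\|q_\gamma\|_N^2\le\hat A^2/G$, where $\hat A=\sum|\hat c_{I,\rho}|$. The remaining set $T$ is the support estimate. If it is empty, output $0$.

3. *Sample selection.* Apply Lemma 4 to $V=\mathrm{span}\{q_\gamma:\gamma\in T\}$. This gives at most $4k$ indices $n_i$ with weights $\sigma_i>0$. For $v\in\mathbb C^N$, write $\mathsf Sv=(\sqrt{\sigma_i}\,v(n_i))_i$.

4. *LS residual.* Let $\Pi_\gamma$ project onto the orthogonal complement of $\{\mathsf Sq_{\gamma'}:\gamma'\in T\setminus\{\gamma\}\}$. The LS residual of frame $u$ is $\Pi_\gamma\mathsf Sy_u$. Choose integer representatives $\rho'$ of the residues $\rho\in\gamma$, with diameter at most $D$ and with one of them, $\omega_\gamma$, in $[0,N)$. Define
$$\zeta_\gamma(u)=e\Big(-\frac{\omega_\gamma(u-u_0)}N\Big)\,\frac{\langle\Pi_\gamma\mathsf Sy_u,\mathsf Sq_\gamma\rangle}{\|\Pi_\gamma\mathsf Sq_\gamma\|_2^2}.\tag{3}$$

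5. *CS-residual.* Apply Lemma 5 to every $\zeta_\gamma$, using the same offsets $u$ for all $\gamma$. This gives integers $\hat m_\gamma$.

6. *Output.* For an integer $m$, let
$$h_{\gamma,m}(t)=\sum_I1_I(t)\sum_{\rho\in\gamma}\hat c_{I,\rho}\,e\big((\rho'+mN)(t-u_0/N)\big).$$
Output $\hat x(t)=\sum_{\gamma\in T}h_{\gamma,\hat m_\gamma}(t/\theta)$.

Samples are taken in two rounds, in steps 1 and 5. The output is a piecewise exponential sum with $J$ pieces and at most $S=O(kL^3)$ terms in all.

## III. Bounding the Initial CS Error

Step 1 needs each $w_Ix$ to have a nearly sparse Fourier series. Bounding the leakage of each sinusoid separately does not help, because the $a_j$ are not controlled by $\|x\|$. Instead, we perturb the window slightly so that it annihilates all $k$ sinusoids exactly.

### A. Sparsity without a Frequency Gap

**Lemma 1 (leakage bound).** Let $z(t)=\sum_{j=1}^ka_je(\lambda_jt)$ with real $\lambda_j$. Suppose that $\sum_j|n-\lambda_j|^{-1}\le1/(64r)$, and let $d=\min_j|n-\lambda_j|$. Then
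$$\Big|\int w(t)z(t)e(-nt)\,dt\Big|\le\frac{40k^24^{-r}}{d}\,\|z\|_{L^2[-3/4,3/4]}.$$

At most $s$ integers $n$ violate the hypothesis, however the $\lambda_j$ cluster. This leads to the following result.

**Theorem 1 (piecewise sparsity).** For every $x$ of the form (1), there are sums $p_I(t)=\sum_{\omega\in E_I}c_{I,\omega}e(\omega t)$, $I\in\mathcal I$, such that:

1. $E_I$ consists of at most $s$ multiples of the integer $1/(2|I|)$;
2. every $\omega\in E_I$ is within $Q^6$ of some $f_j$;
3. $\sum_I\|w_Ix-p_I\|_{L^2(2I)}^2\le25\delta^2\|x\|^2$.

Moreover, $x^\circ:=\sum_I1_Ip_I$ satisfies $\|x-x^\circ\|\lesssim\delta\|x\|$.

Both results are proved in Appendix A.

**Remark 1.** The signal can have a constant fraction of its energy within about $k^{-2}$ of an endpoint. A single window that keeps this energy has very sharp edges, and so spreads every frequency over a wide band. The dyadic intervals avoid this loss at the cost of a logarithm.

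### B. The Initial CS Error

The coefficients of $p_I$ in frame $u$ are
$$c^u_{I,\rho}=\sum_{\omega\equiv\rho\ (\mathrm{mod}\ N)}c_{I,\omega}\,e(\omega u/N).$$

**Lemma 2 (initial CS error bound).** For any power of two $N\ge Q^4$, step 1 uses $O(kL^4\log^2N)$ nonadaptive samples. With probability at least $0.98$,
$$\sum_I2|I|\sum_\rho|\hat c_{I,\rho}-c^{u_0}_{I,\rho}|^2\lesssim\nu^2.\tag{4}$$

If $N$ is large enough to prevent aliasing, step 1 alone solves the problem.

**Theorem 2 (nearly linear time).** There is a nonadaptive algorithm that uses $O(kL^4\log^2(kF/\delta))$ samples and $k\,\mathrm{polylog}(kF/\delta)$ time. It outputs a piecewise exponential sum $\hat x$ with $O(kL^3)$ terms such that $\|\hat x-x\|\lesssim\nu$ with probability at least $0.98$.

The proofs are in Appendix B. Theorem 2 pays for the bandwidth $F$ once for each of the $S$ terms. The LS residual lets us pay only once for each of $k$ groups.

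## IV. Stability over the Frames

Two questions remain. Does the support estimate from frame $u_0$ stay accurate in the other frames? And can noise cause decoding errors in groups that carry much energy?

### A. Signal Model

In the next subsection, $x$, $g$, $y$, $f_j$ and $\nu$ refer to the dilated signal. The dilation ensures the following condition with probability at least $0.99$.

**Assumption 1 (no collisions).** For all $i,j$ and all integers $m\ne0$, we have $|f_i-f_j-mN|>2D$.

This allows arbitrarily close frequencies. It only prevents distant ones from becoming close modulo $N$.

### B. Three Key Lemmas

**Lemma 3 (the support estimate stays accurate).** Suppose that Assumption 1 and (4) hold.

(a) For all complex numbers $z_\gamma$,
$$\tfrac12\sum_{\gamma\in T}|z_\gamma|^2\|q_\gamma\|_N^2\le\Big\|\sum_{\gamma\in T}z_\gamma q_\gamma\Big\|_N^2\le\tfrac32\sum_{\gamma\in T}|z_\gamma|^2\|q_\gamma\|_N^2.$$

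(b) For all integers $m_\gamma$ and all $u\in[0,1)$,
$$\Big\|\sum_{\gamma\in T}\Big[(h_{\gamma,m_\gamma})_u-e\big((m_\gamma+\omega_\gamma/N)(u-u_0)\big)q_\gamma\Big]\Big\|_N\lesssim\nu.$$

(c) There are integers $m^*_\gamma$ with $|m^*_\gamma|\le H$ such that $x^*:=\sum_{\gamma\in T}h_{\gamma,m^*_\gamma}$ satisfies $\|x-x^*\|\lesssim\nu$.

**Lemma 4 (LS from few samples; after [13], [14]).** Let $V\subseteq\mathbb C^N$ have dimension $d\ge1$. One can draw $4d$ indices and weights so that $\mathsf S$ is injective on $V$ and the LS fit $\Lambda v=\arg\min_{q\in V}\|\mathsf S(v-q)\|_2$ satisfies
$$\mathbb E\|\Lambda v\|_N^2\le4\|v\|_N^2\quad\text{for every fixed }v\in\mathbb C^N.$$
For the space in step 3, the draw takes expected time $\mathrm{poly}(kL)$.

**Lemma 5 (one-sparse CS).** There is a nonadaptive procedure with $O(\log H)$ queries and $O(\log^2H)$ time that has the following property. Its first random choice is *good* with probability at least $0.99$, and goodness does not depend on the input. Let
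$$\zeta(u)=\beta e(mu)+\varepsilon(u),\qquad u\in[0,1),$$
where $|\beta|=1$ and $m$ is an integer with $|m|\le H$. Given a good first choice, the procedure fails to return $m$ with probability at most $4096\|\varepsilon\|^2$.

These lemmas are proved in Appendix C. In Lemma 5, the failure probability is proportional to the noise-to-signal energy ratio. The expected energy of the wrongly decoded groups can therefore be charged to the noise, with no union bound over groups.

### C. The Main Result

**Theorem 3 (LS-CS interpolation).** For every $x$ of the form (1) and every square-integrable $g$, the algorithm of Sec. II uses
$$O\big(k\log(2+F/k)+k\log^6(2k/\delta)\big)$$
samples. Its expected running time is $\mathrm{poly}(kL)+O(k^2\log F+k\log^2F)$. With probability at least $0.95$,
$$\|\hat x-x\|\le C(\|g\|+\delta\|x\|).$$

The first term in the sample bound cannot be improved.

**Theorem 4 (lower bound).** Let $C_0\ge1$, $\delta\le1/(4C_0)$ and $F\ge32k$. Suppose that an algorithm, possibly adaptive and randomized, achieves $\|\hat x-x\|\le C_0\nu$ with probability at least $2/3$ on every input. Then it needs $\Omega(k\log(F/k)/\log(2C_0))$ samples.

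Both theorems are proved in Appendix D. The closest earlier lower bound that we know is the on-grid bound of [6], which loses a $\log\log$ factor.

### D. Discussion and Extensions

In the range of Theorem 4, with $C_0$ a large constant, the two bounds differ by at most a factor $O(L^6)$. When $\log(F/k)\ge L^6$ they match, and the sample complexity is $\Theta(k\log(F/k))$.

Our output is piecewise, whereas [3] outputs a single sum of $\tilde O(k^4)$ exponentials. This difference does not affect the sample complexity. The function $\hat x$ is explicitly known and equals $x$ plus noise of norm $O(\nu)$. Running the algorithm of [3] on $\hat x$ therefore gives an output in their format, with error $O(\nu)$, in polynomial time and with no further samples of $y$. The nearly linear *time* of Theorem 2 is claimed only for the piecewise format.

## V. Conclusions

Fourier interpolation without a frequency gap can be done with samples and time nearly linear in $k$. Applying CS to LS residuals reduces the bandwidth-dependent part of the sample cost to the optimal order $k\log(F/k)$. The results are theoretical, and we have not optimized constants or logarithmic powers.

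We leave open whether the additive term $kL^6$ can be removed, and whether a single exponential sum with $\tilde O(k)$ terms can be found efficiently.

## Appendix

### A. Piecewise Sparsity: Proofs of Lemma 1 and Theorem 1

**Proof of Lemma 1.** In this proof, $\widehat h(\xi)=\int h(t)e(\xi t)\,dt$. Put
$$\mu_j=\lambda_j-n,\qquad\alpha_j=\frac1{|\mu_j|}+\frac1{16kr}.$$
The hypothesis gives $d\ge64r$. Let $\kappa_j$ be the convolution of $2r$ uniform probability densities on $[-\alpha_j,\alpha_j]$. Then
$$\widehat\kappa_j(\xi)=\Big(\frac{\sin2\pi\alpha_j\xi}{2\pi\alpha_j\xi}\Big)^{2r}\in[0,1],\qquad\widehat\kappa_j(0)=1.$$
Define $v$ by
$$\widehat v=\widehat wB,\qquad B(\xi)=\prod_{j=1}^k\big(1-\widehat\kappa_j(\xi-\mu_j)\big).$$
Thus $v$ is $w$ convolved with $k$ measures, the $j$th supported in $[-2r\alpha_j,2r\alpha_j]$. Since $\sum_j2r\alpha_j\le\frac1{32}+\frac18<\frac14$, the support of $v$ lies in $[-3/4,3/4]$.

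We have $B(\mu_j)=0$ for every $j$, so
$$\int v(t)z(t)e(-nt)\,dt=\sum_ja_j\widehat v(\mu_j)=0.$$
By Cauchy–Schwarz and Plancherel, it suffices to bound $\|w-v\|_{L^2(\mathbb R)}=\|\widehat w(1-B)\|_{L^2(\mathbb R)}$.

If $|\xi|\le d/2$, then $|\xi-\mu_j|\ge|\mu_j|/2$. Also $\alpha_j|\mu_j|\ge\max\{1,d/(16kr)\}$. Hence
$$0\le1-B(\xi)\le\sum_j(\pi\alpha_j|\mu_j|)^{-2r}\le16k^2r\,9^{-r}/d.$$
Since $\|w\|_{L^2(\mathbb R)}\le1$, this range contributes at most $16k^2r9^{-r}/d$.

If $|\xi|>d/2$, we use $0\le1-B\le1$ and
$$|\widehat w(\xi)|\le\frac1{\pi|\xi|}\Big(\frac{4r}{\pi|\xi|}\Big)^r.$$
This range contributes at most $(8r/(\pi d))^r\le23r9^{-r}/d$, because $8r/(\pi d)<1/9$.

Adding the two contributions and using $r9^{-r}\le4^{-r}$ proves the lemma. ∎

**Proof of Theorem 1.** Fix $I$ and put $z(\tau)=x(t_I+2|I|\tau)$. Its frequencies are $\lambda_j=2|I|f_j$. Let
$$E=\Big\{n\in\mathbb Z:\sum_j|n-\lambda_j|^{-1}>\frac1{64r}\Big\},$$
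with $1/0=\infty$. Let $p_I$ be the part indexed by $E$ of the Fourier series of $wz$ on $[-1/2,1/2]$, written in the variable $t$. Its frequencies are $n/(2|I|)$ for $n\in E$.

*Item 1.* At most $2k$ integers are at distance less than $1$ from some $\lambda_j$. For any other $n\in E$, the terms with $|n-\lambda_j|>128rk$ sum to at most $1/(128r)$. So the terms with $1\le|n-\lambda_j|\le128rk$ sum to more than $1/(128r)$. The total of such terms, over all $n$ and $j$, is at most $2k(1+\ln(128rk))$. Thus
$$|E|\le2k+256rk(1+\ln(128rk))\le s.$$

*Item 2.* Every $n\in E$ is within $64rk$ of some $\lambda_j$. In the variable $t$, this distance is at most $64LkQ^2\le Q^6$.

*Item 3.* For $n\notin E$, the distance $d(n)=\min_j|n-\lambda_j|$ is at least $64$. Hence $\sum_{n\notin E}d(n)^{-2}\le k$. Lemma 1, Parseval's identity and $3I\subseteq[0,1]$ give
$$\|w_Ix-p_I\|^2_{L^2(2I)}\le1600k^516^{-r}\|x\|^2=1600k^5Q^{-8}\|x\|^2.$$
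Sum over the $J\le2Q$ intervals and use $Q\ge2k/\delta$.

Finally, $w_I=1$ on $I$. By Fact 1, the two uncovered end intervals carry energy $\lesssim Q^{-2}k^2\|x\|^2\le\delta^2\|x\|^2$. This gives the bound on $\|x-x^\circ\|$. ∎

### B. Initial CS: Proofs of Lemma 2 and Theorem 2

**Proof of Lemma 2.** The vector given to the sparse FFT has length $P=2|I|N$, which is a power of two with $P\ge1/\delta$. Put
$$\epsilon_I=\big\|\big(1_{2I}(w_Iy-p_I)\big)_{u_0}\big\|_N+\delta\|(w_Iy)_{u_0}\|_N.$$
By (2), Theorem 1 and the bounded overlap of the intervals $2I$,
$$\mathbb E\sum_I\epsilon_I^2\lesssim\|g\|^2+\delta^2\|x\|^2+\delta^2\|y\|^2\lesssim\nu^2.$$
By Markov's inequality, $\sum_I\epsilon_I^2\lesssim\nu^2$ with probability at least $0.99$.

Fix $u_0$. The vector $Z_I$ of samples of $p_I$ on $2I$ has at most $s$ nonzero Fourier coefficients, namely the $c^{u_0}_{I,\rho}$. A successful run of Fact 2 is within $3\epsilon_I$ of $Z_I$ in the norm $\|\cdot\|_N$. Keeping the $s$ largest coefficients at most doubles this distance.

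By Hoeffding's inequality, with probability at least $0.99$ a majority of the runs succeed for every $I$. The ball around the selected outcome then has radius at most $12\epsilon_I$ and contains a successful outcome. So the selected outcome is within $18\epsilon_I$ of $Z_I$. The discrete Parseval identity gives (4).

The number of samples is $O(sJ\log J\log^2N)=O(kL^4\log^2N)$. ∎

**Proof of Theorem 2.** Run step 1 without dilation, with $N$ the least power of two exceeding $2(F+Q^6)$. Represent residues in $[-N/2,N/2)$ and output
$$\hat x(t)=\sum_I1_I(t)\sum_\rho\hat c_{I,\rho}\,e(\rho(t-u_0/N)).$$
All frequencies of $p_I$ lie in this range, so $c^{u_0}_{I,\rho}=c_{I,\rho}e(\rho u_0/N)$. By Parseval's identity on each $2I$, the left side of (4) bounds $\|\hat x-x^\circ\|^2$. Theorem 1 then gives $\|\hat x-x\|\lesssim\nu$.

The window is an explicit spline of degree $r$, so each of its values costs $\mathrm{poly}(L)$ operations. The time bound follows from Fact 2. ∎

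### C. Stability: Proofs of the Key Lemmas

**Proof of Lemma 3.** We first record two estimates. Let $A=\hat A+\sum|c_{I,\omega}|$. Theorem 1 and Parseval's identity give $|c_{I,\omega}|\lesssim Q\|x\|\le Q^2\nu$. By (4), each entry of $\hat c-c^{u_0}$ is $O(Q\nu)$. There are $O(S)=O(Q^2)$ nonzero coefficients, so $A\lesssim Q^4\nu$. Therefore
$$kA^2/G\lesssim\nu^2,\qquad A^2D/N\lesssim\nu^2.\tag{5}$$
Vectors $\phi_{I,\rho}$ on different intervals are orthogonal. On a common interval, summing a geometric series gives, for $\rho_1\neq\rho_2$,
$$|\langle\phi_{I,\rho_1},\phi_{I,\rho_2}\rangle_N|\le\frac1{2\,\mathrm{dist}(\rho_1,\rho_2)}.\tag{6}$$

*Part (a).* Different groups are more than $G$ apart. By (6), the cross terms total at most $\max_\gamma|z_\gamma|^2\hat A^2/(2G)$. By the deletion rule, this is at most $\frac12\sum_\gamma|z_\gamma|^2\|q_\gamma\|_N^2$.

*Part (b).* The endpoints of each $I$ are multiples of $1/N$. Hence
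$$(h_{\gamma,m})_u=\sum_I\sum_{\rho\in\gamma}\hat c_{I,\rho}\,e\big((m+\rho'/N)(u-u_0)\big)\phi_{I,\rho}.$$
Replacing each $\rho'$ by $\omega_\gamma$ causes a total error of at most $2\pi AD/N\lesssim\nu$.

*Part (c)* follows from three claims.

**Claim 1.** $\|\sum_{\gamma\in T}q_\gamma-x^\circ_{u_0}\|_N\lesssim\nu$.

*Proof.* Let $\hat X$ be the sum of $q_\gamma$ over all groups. By (4), $\|\hat X-x^\circ_{u_0}\|_N\lesssim\nu$.

Call a group *relevant* if it is within $G/3$ of the residue of some frequency of $x^\circ$. Each such frequency is within $Q^6$ of some $f_j$. Two groups made relevant through the same $f_j$ are within $2G/3+2Q^6\le G$ of each other, so they coincide. Thus at most $k$ groups are relevant.

Let $Z$ be the sum of $q_\gamma$ over the irrelevant groups. By (6), its inner product with $\hat X-Z-x^\circ_{u_0}$ is $O(A^2/G)$. Hence
$$\|Z\|_N^2\le\|\hat X-x^\circ_{u_0}\|_N^2+O(A^2/G)\lesssim\nu^2.$$
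For any set of groups, (6) shows that $\|\sum q_\gamma\|_N^2$ and $\sum\|q_\gamma\|_N^2$ differ by at most $A^2/G$. So the irrelevant groups have total energy $O(\nu^2)$.

The groups outside the largest $k$ have no more total energy than the irrelevant ones. The deletion rule removes at most a further $kA^2/G\lesssim\nu^2$. Thus $\|\sum_{\gamma\notin T}q_\gamma\|_N\lesssim\nu$, and the claim follows. □

**Claim 2.** There are integers $m^*_\gamma$, with $|m^*_\gamma|\le H$, such that any two frequencies occurring in $x^*$ or $x^\circ$ either differ by at most $D$ as integers, or are more than $G$ apart modulo $N$.

*Proof.* Take the residues of all groups together with those of $x^\circ$, and join residues at distance at most $G$. There are at most $2S$ of them. Lifting a spanning tree shows that each component has a set $U$ of integer representatives with diameter at most $D$. Since $2D<N$, such a set is unique up to translation by a multiple of $N$.

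Suppose that $x^\circ$ has one frequency in $U+mN$ and another in $U+m'N$. Then, for some $i,j$,
$$|f_i-f_j-(m-m')N|\le D+2Q^6\le2D.$$
Assumption 1 forces $m=m'$. So a single translate of $U$ contains all frequencies of $x^\circ$ belonging to the component. Select that translate. If the component has no such frequency, select a translate meeting $[0,N)$.

Each group $\gamma$ lies in one component. By uniqueness, its selected representatives are $\rho'+m^*_\gamma N$ for a single integer $m^*_\gamma$. They have absolute value at most $F+2N$, so $|m^*_\gamma|\le H$. Frequencies in the same component now differ by at most $D$, and different components are more than $G$ apart. □

**Claim 3.** $\|x^*-x^\circ\|\lesssim\nu$.

*Proof.* Put $b=x^*-x^\circ$. Its frames have the form
$$b_u=\sum_{I,\omega}b_{I,\omega}\,e(\omega u/N)\,\phi_{I,\omega},\qquad\sum|b_{I,\omega}|\le A.$$
Expand $\|b_u\|_N^2$ as a sum over pairs of terms. For a pair of frequencies within $D$, the phase factor changes by at most $2\pi D/N$ as $u$ varies. For every other pair, Claim 2 and (6) bound the inner product by $1/(2G)$. By (5),
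$$\big|\|b_u\|_N^2-\|b_{u_0}\|_N^2\big|\le A^2(2\pi D/N+1/G)\lesssim\nu^2.$$
Since $x^*_{u_0}=\sum_{\gamma\in T}q_\gamma$, Claim 1 gives $\|b_{u_0}\|_N\lesssim\nu$. Now integrate over $u$ and use (2). □

Claim 3 and Theorem 1 prove (c). ∎

**Proof of Lemma 4.** Take an orthonormal basis of $V$, and let $a(n)\in\mathbb C^d$ list the conjugates of its values at $n$. Then $\frac1N\sum_na(n)a(n)^*=\mathrm{Id}$.

Start with $M=d\,\mathrm{Id}$. We maintain $M\succ0$ and $\operatorname{tr}M^{-1}=1$, which imply $M\succeq\mathrm{Id}$. At each step, put
$$Z=(M-\tfrac12\mathrm{Id})^{-1},\qquad W=\frac{Z^2}{\operatorname{tr}Z-1}-Z,\qquad\psi(n)=a(n)^*Wa(n).$$
Let $p_l$ and $z_l$ be corresponding eigenvalues of $M^{-1}$ and $Z$. Then $z_l=p_l+p_lz_l/2$ and $z_l\le2p_l$. With $\tau=\sum_lp_lz_l$, we get $\operatorname{tr}Z=1+\tau/2\le2$. Since $\sum_lp_l=1$, Cauchy–Schwarz gives
$$\operatorname{tr}Z^2=\tau+\tfrac12\sum_lp_lz_l^2\ge\tau+\tau^2/2.$$
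Hence the mean of $\psi$, which is $\operatorname{tr}W$, is at least $1$.

Draw $n_i$ with probability proportional to $\max\{\psi(n),0\}$, and put $\sigma_i=1/\psi(n_i)$. With $a=a(n_i)$, replace $M$ by $M-\frac12\mathrm{Id}+\sigma_iaa^*$. By the Sherman–Morrison formula, the trace of the new inverse is
$$\operatorname{tr}Z-\frac{a^*Z^2a}{\psi(n_i)+a^*Za}=1.$$
So the invariant is preserved. Moreover, $\mathbb E[\sigma_i|v(n_i)|^2]\le\|v\|_N^2$ for every fixed $v$.

After $4d$ steps, $M\succ0$ says that $\sum_i\sigma_ia(n_i)a(n_i)^*\succ d\,\mathrm{Id}$. Thus $\mathsf S$ is injective on $V$, and
$$d\|\Lambda v\|_N^2\le\|\mathsf S\Lambda v\|_2^2\le\|\mathsf Sv\|_2^2.$$
The right side has expectation at most $4d\|v\|_N^2$.

To draw $n_i$, use rejection sampling with the envelope $a(n)^*Z^2a(n)/(\operatorname{tr}Z-1)$. The acceptance probability is at least $\operatorname{tr}W/(\operatorname{tr}W+2)\ge1/3$. For the space in step 3, the sum of the envelope over any index interval is a combination of at most $S^2$ geometric series. The same is true of each entry of the Gram matrix. So we can form the basis, and sample from the envelope by bisection, in time $\mathrm{poly}(S,\log N)=\mathrm{poly}(kL)$. ∎

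**Proof of Lemma 5.** Let $\ell=\lceil\log_2(2H+1)\rceil$, and let $K$ be the power of two in $[\ell,2\ell)$. We find the lowest $\lceil\ell/\log_2K\rceil\le K$ digits of $m$ in base $K$. The resulting residue determines $m$. Put $R=\lceil18\ln(100K)\rceil$.

First draw $b_1,\dots,b_R$ independently and uniformly from $\{0,\dots,K-1\}$. Call this choice good if, for every $d\not\equiv0\pmod K$, at least $R/3$ indices $l$ satisfy $|e(b_ld/K)-1|\ge\sqrt2$. Each index does so with probability at least $1/2$, because $e(b_ld/K)$ is uniform on a group containing $-1$. By Hoeffding's inequality, the choice is good except with probability $Ke^{-R/18}\le0.01$.

For each digit position $i=0,1,\dots$ and each $l\le R$, draw an independent uniform $u_{il}$. With arguments taken modulo $1$, compute
$$P_{il}=\zeta(u_{il}+b_l/K^{i+1})\,\overline{\zeta(u_{il})}.$$
Suppose that $m_i=m\bmod K^i$ is known. Index $l$ votes for the digit $d$ if
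$$\big|P_{il}-e\big(b_l(m_i+dK^i)/K^{i+1}\big)\big|<1/\sqrt2.$$
Select a digit with the most votes. In all, this uses $O(\ell)$ queries and $O(\ell^2)$ time.

Call a pair of queries *corrupted* if $|\varepsilon|>1/4$ at either point. An uncorrupted pair has $P_{il}$ within $9/16$ of $e(mb_l/K^{i+1})$. Suppose that fewer than $R/6$ pairs at position $i$ are corrupted. Then the true digit gets more than $5R/6$ votes. By goodness, every other digit gets fewer than $5R/6$.

Let $p\le16\|\varepsilon\|^2$ be the measure of $\{|\varepsilon|>1/4\}$. We may assume $p\le1/256$, since otherwise the claimed bound exceeds $1$. Pairs are corrupted independently, each with probability at most $2p$. So a given position has at least $R/6$ corrupted pairs with probability at most
$$2^R(2p)^{R/6}=(128p)^{R/6}\le256p\,2^{-R/6}\le256p/K.$$
Summing over positions bounds the failure probability by $256p\le4096\|\varepsilon\|^2$. ∎

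### D. Proofs of Theorems 3 and 4

**Proof of Theorem 3.**

*Dilation.* Let $\Delta=|f_i-f_j|$ for two original frequencies. The point $\theta\Delta$ can be within $2D$ of a nonzero multiple of $N$ only if $\Delta\ge N/2$. It is uniform on an interval of length $\Delta/Q^2$. That interval meets at most $\Delta/(Q^2N)+2$ forbidden intervals, each of length $4D$. So the probability of a collision is at most $20Q^2D/N\le20Q^{-6}$.

There are at most $k^2\le Q^2/16$ pairs, and $Q\ge4$. Hence Assumption 1 holds with probability at least $0.99$.

Dilation at most doubles $\nu$. By Fact 1, the part of the original $x$ on $[\theta,1]$ has norm $O(\delta\|x\|)$. It therefore suffices to bound the error for the dilated signal. Fix an outcome of the initialization and of step 1 for which Assumption 1 and (4) hold. If $T$ is empty, Lemma 3(c) already gives the result.

*The residuals are one-sparse.* By Lemma 3(b), Lemma 3(c) and (2),
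$$y_u=\sum_{\gamma\in T}e\big((m^*_\gamma+\omega_\gamma/N)(u-u_0)\big)q_\gamma+\xi_u,\qquad\int_0^1\|\xi_u\|_N^2\,du\lesssim\nu^2.$$
Write $\Lambda y_u=\sum_\gamma z_\gamma(u)q_\gamma$. The vector $\mathsf S(y_u-\Lambda y_u)$ is orthogonal to every $\mathsf Sq_\gamma$, so the quotient in (3) equals $z_\gamma(u)$. Since $\Lambda$ is linear and fixes $V$,
$$\zeta_\gamma(u)=e(m^*_\gamma(u-u_0))+\varepsilon_\gamma(u),$$
where $|\varepsilon_\gamma(u)|$ is the modulus of the coefficient of $q_\gamma$ in $\Lambda\xi_u$. Lemma 3(a) and Lemma 4 give
$$\mathbb E\sum_{\gamma\in T}\|q_\gamma\|_N^2\|\varepsilon_\gamma\|^2\le2\int_0^1\mathbb E\|\Lambda\xi_u\|_N^2\,du\lesssim\nu^2.\tag{7}$$

*Decoding errors.* The randomness of step 5 is independent of the earlier steps. Condition on its first choice being good. Let $\mathcal E$ be the sum of $\|q_\gamma\|_N^2$ over the groups with $\hat m_\gamma\ne m^*_\gamma$. Lemma 5 and (7) give $\mathbb E\,\mathcal E\lesssim\nu^2$. So $\mathcal E\lesssim\nu^2$ with probability at least $0.99$.

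By Lemma 3(a) and 3(b), every frame of $\sum_\gamma h_{\gamma,\hat m_\gamma}-x^*$ has squared norm $O(\mathcal E+\nu^2)$. Now (2) and Lemma 3(c) give the error bound. The failure probabilities sum to at most $0.01+0.02+0.01+0.01=0.05$.

*Cost.* Step 1 takes $O(kL^6)$ samples, because $\log N=O(L)$. Step 5 reads at most $4k$ entries from each of $O(\log H)=O(\log(2+F/k))$ frames. Steps 1–3 and the pseudoinverse for the LS fit take expected time $\mathrm{poly}(kL)$. Each frame then costs $O(k^2)$ operations, and decoding each group costs $O(\log^2H)$. ∎

**Proof of Theorem 4.** By [17, Lemma 10.12], there are $M\ge(\lfloor F\rfloor/(4k))^{k/2}$ subsets of $\{1,\dots,\lfloor F\rfloor\}$ of size $k$ whose pairwise intersections have size less than $k/2$.

For each subset, choose signs so that the sum $x=\sum_f\pm e(ft)$ over that subset satisfies $\int_0^1|x|^4\le3k^2$. This is possible because random signs satisfy the bound on average. These $M$ signals have norm $\sqrt k$, and their pairwise distances exceed $\sqrt k$.

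Put $\epsilon=1/(10C_0)$. Where $|x(t)|\le\sqrt k/\epsilon$, define $y(t)$ by rounding the real and imaginary parts of $x(t)$ to the nearest multiples of $\epsilon\sqrt k$. Elsewhere put $y(t)=0$. Then
$$\|y-x\|^2\le\epsilon^2k+\frac{\epsilon^2}k\int_0^1|x|^4\le4\epsilon^2k.$$
Hence $C_0\nu\le0.45\sqrt k$, and a successful output identifies $x$ among the $M$ signals.

By averaging, some fixed choice of the algorithm's randomness succeeds on at least $2M/3$ of the signals. Every sample lies in one alphabet of size $O(\epsilon^{-4})$. An algorithm with $m$ samples therefore has at most $(C\epsilon^{-4})^m$ possible outputs on these inputs. Thus $(C\epsilon^{-4})^m\ge2M/3$, which gives the bound. ∎

## References

[1] N. Vaswani, "LS-CS-residual (LS-CS): Compressive sensing on least squares residual," arXiv:0911.5524, 2009.

[2] X. Chen, D. M. Kane, E. Price and Z. Song, "Fourier-sparse interpolation without a frequency gap," *FOCS*, 2016.

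[3] Z. Song, B. Sun, O. Weinstein and R. Zhang, "Quartic samples suffice for Fourier interpolation," *FOCS*, 2023.

[4] X. Chen and E. Price, "Active regression via linear-sample sparsification," *COLT*, 2019.

[5] E. Price and Z. Song, "A robust sparse Fourier transform in the continuous setting," *FOCS*, 2015.

[6] H. Hassanieh, P. Indyk, D. Katabi and E. Price, "Nearly optimal sparse Fourier transform," *STOC*, 2012; arXiv:1201.2501.

[7] R. Zhang, "Optimal extrapolation bounds for sparse Fourier sums," arXiv:2607.10501, 2026.

[8] D. Cai, X. Chen, X. Shao and Y. Wang, "Improved algorithms for learning Fourier-sparse signals," arXiv:2608.06385, 2026.

[9] D. Cai, X. Chen, X. Shao and Y. Wang, "Learning Fourier-sparse signals and multiband signals," arXiv:2609.02977, 2026.

[10] M. Cheraghchi and J. Lyu, "A nonadaptive sparse Fourier transform in every dimension," arXiv:2611.25334, 2026.

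[11] V. Cevher, M. Kapralov, J. Scarlett and A. Zandieh, "An adaptive sublinear-time block sparse Fourier transform," *STOC*, 2017.

[12] D. Lawlor, Y. Wang and A. Christlieb, "Adaptive sub-linear time Fourier algorithms," arXiv:1207.6368, 2012.

[13] J. Batson, D. A. Spielman and N. Srivastava, "Twice-Ramanujan sparsifiers," *SIAM J. Comput.*, vol. 41, 2012.

[14] A. Chkifa and M. Dolbeault, "Randomized least-squares with minimal oversampling and interpolation in general spaces," *SIAM J. Numer. Anal.*, vol. 62, 2024.

[15] G. Kós, "Two Turán type inequalities," *Acta Math. Hungar.*, vol. 119, 2008.

[16] T. Erdélyi, "Inequalities for exponential sums," *Sb. Math.*, vol. 208, 2017.

[17] S. Foucart and H. Rauhut, *A Mathematical Introduction to Compressive Sensing*, Birkhäuser, 2013.
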